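\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,a4wide,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\emphbf}[1]{\textbf{#1}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\modu}{mod}
\DeclareMathOperator{\proj}{proj}
\DeclareMathOperator{\add}{add}
\DeclareMathOperator{\image}{Im}
\DeclareMathOperator{\op}{op}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fn}{\mathfrak{n}}
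\newcommand{\bS}{\mathbb{S}}
\newcommand{\ti}{\mathtt{i}}
\newcommand{\tj}{\mathtt{j}}
\newcommand{\tn}{\mathtt{n}}

\begin{document}

\title{Bounded cuts of modules over tame algebras and bocses}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Drozd's reduction of bocses describes the modules over a tame algebra one dimension at a time. In this article, we prove a structure theorem which holds in all dimensions at once. After factoring out a submodule with at most $12$ generators, every module over a tame algebra falls into two direct summands, each of which needs at most three quarters of the original number of generators. The constant does not depend on the algebra, whereas over a wild algebra a positive proportion of the generators may have to be removed. We prove a similar dichotomy for directed bocses, that is, for standardly filtered modules over quasi-hereditary algebras. As an application, we establish Elek's conjecture on amenable representation type over all perfect fields, including its original setting of finite fields. The proof changes Belitski\u\i's canonical form so that each of its loops is attached to the remainder through one row and one column.
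\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Unless we say otherwise, $\Bbbk$ is an algebraically closed field, and algebras and modules are finite dimensional. Bocses were introduced by Ro\u\i ter \cite{Roi79} in order to treat matrix problems by induction. Their best known application is Drozd's theorem \cite{Dro80} (see also \cite{CB88}) that every algebra is either \emphbf{tame}, so that its indecomposable modules of each dimension come in finitely many one-parameter families, or \emphbf{wild}. Bocses also govern quasi-hereditary algebras. Koenig, K\"ulshammer, and Ovsienko \cite{KKO14} identified the category $\cF(\Delta)$ of standardly filtered modules with the category of modules over a directed bocs, and K\"ulshammer and Miemietz \cite{KM21} proved that this bocs is unique once it is required to be basic. Drozd's dichotomy was extended to $\cF(\Delta)$ by Bautista, P\'erez, and Salmer\'on \cite{BPS}.

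Drozd's reduction deals with one dimension at a time, and so do most of the general theorems resting on it. An example is Crawley-Boevey's theorem \cite{CB88} that almost all indecomposables of each dimension over a tame algebra are fixed by the Auslander--Reiten translation (for the converse, see \cite{ZX14, CCWX26}). Such results do not say what a single module of very large dimension looks like. In the examples which are understood, it resembles a Jordan block, a string, or a band, and it falls apart when a few basis vectors are removed.

In 2017, Elek \cite{Ele17} turned a weak form of this observation into a definition. An algebra is of \emphbf{amenable representation type} if for each $\varepsilon>0$ there is a number $L_\varepsilon$ such that every module $M$ has a submodule of dimension at least $(1-\varepsilon)\dim M$ which is a direct sum of modules of dimension at most $L_\varepsilon$. Working over finite fields, he conjectured that this property is equivalent to tameness, and he verified it for string algebras and for wild Kronecker algebras. Eckert proved amenability for tame hereditary, tame concealed, and clannish algebras \cite{Eck18, Eck20b, Eck22a}, obtained partial results for tubular algebras \cite{Eck22b}, and showed that finitely controlled wild algebras are not amenable \cite{Eck20a}; see also \cite{Rei24}. The positive results rely on a known description of the modules in question.

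Amenability allows the removal of a fixed proportion of the module. We show that tame algebras have a much stronger property: a bounded amount suffices, and the bound is the same for all algebras. Write $g(M)$ for the length of the top of $M$. A \emphbf{cut} of $M$ is a submodule $L\subseteq M$ such that
\[M/L\cong M_1\oplus M_2\qquad\text{with}\qquad g(M_1),\,g(M_2)\leq \tfrac34\, g(M).\]

\begin{thmx}\label{thmA}
Let $A$ be an algebra.
\begin{enumerate}[(i)]
\item If $A$ is tame, then every $A$-module has a cut $L$ with $g(L)\leq 12$.
\item If $A$ is wild, then there are $\gamma>0$ and $A$-modules $M$ with $g(M)$ arbitrarily large, all of whose cuts satisfy $g(L)\geq\gamma\, g(M)$.
\end{enumerate}
\end{thmx}

Thus an algebra is tame if and only if all its modules have cuts with at most $12$ generators. This criterion involves no families of modules, and a single module suffices to certify wildness.

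For a module $M\in\cF(\Delta)$, let $\ell(M)$ be the number of factors in a standard filtration. This is the dimension of the corresponding module over the basic directed bocs. A \emphbf{$\Delta$-cut} of $M$ is a submodule $N_1\oplus N_2$ such that $N_1$, $N_2$, and $M/(N_1\oplus N_2)$ lie in $\cF(\Delta)$ and $\ell(N_1),\ell(N_2)\leq\frac34\ell(M)$. Its \emphbf{size} is $\ell(M/(N_1\oplus N_2))$.

\begin{thmx}\label{thmB}
Let $R$ be a quasi-hereditary algebra with $\tn$ standard modules.
\begin{enumerate}[(i)]
\item If $\cF(\Delta)$ is tame, then each of its modules has a $\Delta$-cut of size at most $4\tn+44$.
\item If $\cF(\Delta)$ is wild, then there are $\gamma>0$ and modules $M\in\cF(\Delta)$ with $\ell(M)$ arbitrarily large, all of whose $\Delta$-cuts have size at least $\gamma\,\ell(M)$.
\end{enumerate}
\end{thmx}

Note that $R$ itself may be wild in (i). Repeated cutting gives amenability with the best possible order of growth of $L_\varepsilon$. Together with a descent argument, this settles Elek's conjecture over the fields for which it was posed.

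\begin{thmx}\label{thmC}
Let $A$ be an algebra over a perfect field $k$, for instance a finite field. Then $A$ is of amenable representation type if and only if $A\otimes_k\overline{k}$ is tame. If $A$ is tame and $k=\overline{k}$, one can take $L_\varepsilon=48(\dim A)^2/\varepsilon$.
\end{thmx}

The idea of the proof is best seen by comparison with tree modules. If a module has a basis whose coefficient quiver is a tree, one cuts it at a centroid of that tree. (Eckert \cite{Eck22a} similarly uses planar coefficient quivers.) A general module is given by a matrix, namely its projective presentation, and Belitski\u\i's algorithm \cite{Bel00, Ser00} brings this matrix to a canonical form. The algorithm is the matrix version of the reduction of bocses, and it consists of regularisations, edge reductions, and loop reductions. It is known that the entries equal to $1$ which it creates, the links, form a spanning forest \cite{Ser00, ZX14}. The obstacle comes from the eigenvalues left by loop reductions. These create cycles, which can be nested to any depth, so the canonical form is only a tree of clusters. The central cluster may be large and may carry many links.

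Tameness enters in two ways. Changing one eigenvalue to a generic one is a perturbation of rank one, and in a tame problem it splits the corresponding cluster off as a direct summand. This deals with large clusters. For a small cluster, the same fact shows that each link can be moved into one distinguished row or column. Moving the links creates new entries between the branches of the tree, and these may have large rank. The key observation is that they form a triangular truncation of a matrix of bounded rank, provided the branches are ordered by the time at which the algorithm attached them. We therefore separate the early branches from the late ones. This gives the following technical main result, whose terms are defined in Section \ref{sec:basics}.

\begin{thmx}\label{thmD}
Let $(\cK,\cN)$ be a tame bimodule problem with a weight $w$. Let $P\neq 0$ be an object all of whose indecomposable summands have weight less than $\frac14w(P)$. Then for every matrix $x$ on $P$ there is a matrix $y$ of rank at most $6$ such that
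\[(P,x+y)\cong (P_1,x_1)\oplus(P_2,x_2)\qquad\text{with}\qquad w(P_1),\,w(P_2)\leq\tfrac34\, w(P).\]
\end{thmx}

The article is organised as follows. In Section \ref{sec:belitskii}, we recall bimodule problems and Belitski\u\i's algorithm. In Section \ref{sec:loops}, we study loops in tame problems and show how to move links. Theorem \ref{thmD} is proved in Section \ref{sec:cutting}. In Section \ref{sec:main}, we pass from matrices to modules and deduce Theorems \ref{thmA}, \ref{thmB}, and \ref{thmC}.

\section{Bimodule problems and Belitski\u\i's algorithm}\label{sec:belitskii}

In this section, we fix our conventions on bimodule problems (Section \ref{sec:basics}), describe the algorithm (Section \ref{sec:canonical}), and collect the properties of its output which we need (Section \ref{sec:components}). This material is known. We refer to \cite{Bel00, Ser00} for further details, and to \cite{CB90} for bimodule problems and their relation to bocses.

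\subsection{Basic definitions}\label{sec:basics}
A \emphbf{bimodule problem} $(\cK,\cN)$ consists of a $\Bbbk$-linear Krull--Schmidt category $\cK$ and a $\cK$-bimodule $\cN$, such that all $\cK(P,Q)$ and $\cN(P,Q)$ are finite dimensional. We think of the elements of $\cN(P,Q)$ as maps from $P$ to $Q$ and write the actions of $\cK$ as composition. A \emphbf{matrix} on $P$ is an element $x\in\cN(P,P)$. A morphism $(P,x)\to(Q,y)$ is a $g\in\cK(P,Q)$ with $gx=yg$. Matrices again form a Krull--Schmidt category.

\begin{defn}
\begin{enumerate}[(i)]
\item A \emphbf{two-parameter family} is a morphism from a two-dimensional variety to some $\cN(P,P)$ whose values are indecomposable, and which meets each isomorphism class in finitely many points. The problem is \emphbf{tame} if it has no two-parameter family.
\item A matrix on $P$ has \emphbf{rank at most $r$} if it is a sum of $r$ matrices, each of which factors through an indecomposable object $X$ of $\cK$. This means that it lies in $\cK(X,P)\,\cN(P,X)$ or in $\cN(X,P)\,\cK(P,X)$ as a single product.
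\item A \emphbf{weight} is an additive function from isomorphism classes of objects of $\cK$ to $\mathbb{R}_{\geq0}$.
\end{enumerate}
\end{defn}

\subsection{Canonical forms}\label{sec:canonical}
Fix $P=\bigoplus_j X_j\otimes\Bbbk^{m_j}$ with pairwise non-isomorphic indecomposables $X_j$, and put $\Lambda=\cK(P,P)$ and $V=\cN(P,P)$. Then $\Lambda=\prod_j M_{m_j}(\Bbbk)\oplus\rad\Lambda$. We call the standard basis vectors of the $\Bbbk^{m_j}$ \emphbf{points}. For a set $Z$ of points, let $1_Z\in\Lambda$ be the corresponding diagonal idempotent. For an element or subspace $U$ of $\Lambda$ or $V$, we write
\[U(Z,Z')=1_{Z'}U1_Z,\qquad U(Z)=U(Z,Z).\]

Choose a basis $n_1,n_2,\dots$ of $\bigoplus_{i,j}\cN(X_i,X_j)$, each member lying in one summand, such that multiplication by the radical of $\cK$ on either side sends $n_\alpha$ into the span of the $n_\beta$ with $\beta>\alpha$. Then $V$ has a basis of elements $n_\alpha\otimes E_{qp}$, where $E_{qp}$ is a matrix unit. We call such an element an \emphbf{entry} from the point $p$ to the point $q$.

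A \emphbf{stage} consists of the following data.
\begin{itemize}
\item A partition of the basis of each $\Bbbk^{m_j}$ into intervals, called \emphbf{strips}, and an equivalence relation on the set of all strips such that equivalent strips have the same size. Let $\fp\subseteq\Lambda$ be the sum of $\rad\Lambda$ and the block upper triangular matrices. Let $S\subseteq\fp$ consist of the block diagonal matrices which have equal blocks at equivalent strips.
\item A $\fp$-subbimodule $W\subseteq V$ which is a sum of \emphbf{blocks}. A block is the span of the entries with given $\alpha$ from a given strip to a given strip.
\item A linear combination $x^\circ$ of entries outside $W$ which commutes with $S$.
\end{itemize}
We require that the algebra $\Gamma=\{a\in\fp\mid [a,x^\circ]\in W\}$ equals $S\oplus J$, where $J=\Gamma\cap\rad\fp$.

Suppose that $W\neq0$ and $x\in x^\circ+W$. Among the blocks of $W$, let $B$ be the one with smallest $\alpha$, then with lowest row strip, and then with leftmost column strip. The sum $W'$ of the other blocks of $W$ is a $\fp$-subbimodule containing $(\rad\fp)W+W(\rad\fp)$. Let $b$ be the component of $x$ in $B$. The image of $[J,x^\circ]$ in the simple $S$-bimodule $W/W'\cong B$ is a subbimodule, so exactly one of the following three cases occurs.

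\begin{description}
\item[Regularisation] The image is $B$. For $\phi\in J$, conjugation by $1+\phi$ adds $[\phi,x^\circ]$ to $x$ modulo $W'$. We use this to make $b=0$, and we keep the strips.
\item[Edge] The image is zero and the two strips of $B$ are inequivalent. Conjugating by a unit of $S$, we make $b=\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$, where $1$ is an identity matrix. We subdivide both strips accordingly and declare the two strips of this identity matrix equivalent.
\item[Loop] The image is zero and the two strips are equivalent. Conjugating by a unit of $S$, we bring $b$ to Jordan form. The $j$-th vectors of the Jordan chains of length $h$ and eigenvalue $\lambda$, counted from the eigenvector, form a new strip $(\lambda,h,j)$. We order these strips by $\lambda$, then by increasing $j$, and then by decreasing $h$. Strips with the same $(\lambda,h)$ are declared equivalent. In this order, $b$ is upper triangular.
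\end{description}
In the last two cases, the subdivision is copied to all equivalent strips. The centraliser $Z_S(b)$ of $b$ in $S$ is then block upper triangular, and it is the sum of the new algebra $S$ and of strictly block upper triangular matrices. In all three cases, replacing $W$ by $W'$ and $x^\circ$ by $x^\circ+b$ gives a new stage.

We start with one strip for each $j$, the trivial equivalence relation, $W=V$, and $x^\circ=0$, and we stop when $W=0$. Such a sequence of steps is a \emphbf{run}. We number its stages by $t=0,\dots,N$, and write $\fp_t,S_t,W_t,\Gamma_t,J_t,B_t$, and $x_t$ for $x^\circ$. Step $t$ leads from stage $t$ to stage $t+1$. By construction,
\begin{equation}\label{eq:gamma}
\Gamma_{t+1}=\{a\in\fp_t\mid [a,x_{t+1}]\in W_{t+1}\},
\end{equation}
and this algebra equals $Z_{S_t}(b)\oplus J_t$ unless step $t$ is a regularisation. The matrix $x_N$ is a \emphbf{canonical form}. It is isomorphic to the matrix we started from, and $x_t$ is its part outside $W_t$. Starting from stage $t$, the algorithm can be applied to any matrix in $x_t+W_t$, and it then conjugates only by units of $\Gamma_t$. The \emphbf{pattern} of a run consists of all its data except the values of the eigenvalues. There are finitely many patterns for a given $P$.

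\subsection{Components and morphisms}\label{sec:components}
At any stage, an equivalence class of strips of size $m$ gives $m$ \emphbf{components}, the $i$-th of which consists of the $i$-th points of these strips. For a component $Z$ of stage $t$, the idempotent $1_Z$ is primitive in $S_t$, and $\Gamma_t(Z)=\Bbbk1_Z\oplus J_t(Z)$. The matrix $x_t$ has no entries between different components. The components in one class are identified by the matrix units of $S_t$.

A regularisation does not change the components. An edge step joins pairs of components, each pair by one entry with coefficient $1$. In a loop step, each Jordan chain of length $h$ joins $h$ components along a path of $h-1$ such entries. These entries are the \emphbf{links}. If step $t$ is a loop, we call the components of stage $t$ in the class concerned its \emphbf{loop components}. For such a component $C$, the space $B_t(C)$ is spanned by one entry, the \emphbf{loop entry} of $C$. The \emphbf{loop block} of a matrix in $x_t+W_t$ is its component in $B_t$.

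Let $\fn$ be the sum of $\rad\Lambda$ and the strictly upper triangular matrices. Then $J_t\subseteq\rad\fp_t\subseteq\fn\subseteq\fp_t$ for all $t$. We order the entries first by the step in which their block is treated, then by rows from bottom to top, and then from left to right. Each $W_t$ is spanned by a final segment. Multiplication by $\fn$ on either side sends an entry to a combination of \emphbf{later} ones.

Let $Z_1,\dots,Z_n$ be unions of components of stage $t$, let $T_1,\dots,T_n$ be vector spaces, and put $Q=\bigoplus_j1_{Z_j}P\otimes T_j$. If $U$ is one of the spaces attached to a stage $s\leq t$, or any $W_s$, we use the same letter for $\bigoplus_{j,l}U(Z_j,Z_l)\otimes\Hom(T_j,T_l)$. Similarly, $x_s$ also denotes $\sum_jx_s(Z_j)\otimes1$.

\begin{lem}\label{lem:full}
Let $y,\tilde y\in x_t+W_t$ be matrices on $Q$ and let $g\in\cK(Q,Q)$ satisfy $gy-\tilde yg\in W_t$. Then $g\in\Gamma_t$. If step $t$ is a loop and $gy-\tilde yg\in W_{t+1}$, then the component of $g$ in $S_t$ intertwines the loop blocks of $y$ and $\tilde y$.
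\end{lem}

\begin{proof}
Suppose that $g\in\Gamma_s$ with $s<t$. Since $W_{s+1}$ is a $\fp_s$-bimodule containing $y-x_{s+1}$ and $\tilde y-x_{s+1}$, we obtain $[g,x_{s+1}]\in W_{s+1}$. Hence $g\in\Gamma_{s+1}$ by \eqref{eq:gamma}, and the first claim follows by induction. The second holds because $S_t$ commutes with $x_t$, while $[J_t,x_t]$, $J_tW_t$, and $W_tJ_t$ lie in $W_{t+1}$.
\end{proof}

\section{Loops in tame bimodule problems}\label{sec:loops}

Throughout this section, $(\cK,\cN)$ is tame. We show that generic eigenvalues do not interact with the rest of a matrix (Section \ref{sec:generic}), and we use this to move entries to the row and column of a loop (Section \ref{sec:ports}).

\subsection{Generic eigenvalues}\label{sec:generic}
We say that a step \emphbf{touches} a component if its block contains an entry starting or ending in that component. The next proposition is a form of the key step in Drozd's proof, cf.\ \cite{Dro80, CB88, Ser00}. We include a proof because we need this precise statement. The last family in the proof reflects the known failure of a finite Bruhat decomposition over the dual numbers, cf.\ \cite{OPV06}.

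\begin{prop}\label{prop:generic}
For each $P$ there is a finite set $\Sigma\subset\Bbbk$ with the following property. In every run on $P$, the component formed by a Jordan chain with eigenvalue outside $\Sigma$ is afterwards touched only by regularisations.
\end{prop}

\begin{proof}
Suppose not. Then there is a sequence of runs, indexed by $i\in\mathbb{N}$, which violate the assertion for pairwise different eigenvalues. After passing to a subsequence, all runs have the same pattern, and each eigenvalue in the pattern is either independent of $i$ or takes pairwise different values. A \emphbf{moving chain} is a component formed by a Jordan chain whose eigenvalue is of the second kind. A component is \emphbf{constant} if only eigenvalues of the first kind were involved in its formation.

Let $r$ be the first step which touches a moving chain and is not a regularisation. Then each component of stage $r$ is either constant or a moving chain made of constant loop components. Choose components $Z,Z'$ of stage $r$, not both constant, with $B_r(Z,Z')\neq0$. The argument below is left-right symmetric. We may therefore assume that $Z$ is a moving chain formed in step $t$ with eigenvalue $\lambda_i$, and that $Z'$ is either constant or a moving chain formed in a step $t'\geq t$ with eigenvalue $\mu_i$.

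Let $C$ be the loop component of the chain $Z$ which no link of the chain leaves, let $e$ be its loop entry, and put $x_C=x_t(C)$. If $Z'$ is a moving chain, let $C'$ be its loop component which no link of the chain enters, let $e'$ be its loop entry, and put $x_{C'}=x_{t'}(C')$. If $Z'$ is constant, put $C'=Z'$, $t'=r$, $x_{C'}=x_r(C')$, $e'=0$, and $\mu_i=0$. These data are independent of $i$, and so are the maps
\[d_{\lambda,\mu}\colon J_t(C,C')\to W_{t+1}(C,C'),\qquad \phi\mapsto(x_{C'}+\mu e')\phi-\phi(x_C+\lambda e).\]

\begin{description}
\item[Claim 1] The map $d_{\lambda_i,\mu_i}$ is not surjective.
\end{description}
Consider $d=[x_r,-]\colon J_t(Z,Z')\to W_{t+1}(Z,Z')$. If the entry spanning $B_r(Z,Z')$ were of the form $d\phi$, then $\phi$ would lie in $\Gamma_r\cap\rad\fp_r=J_r$, and step $r$ would be a regularisation. So $d$ is not surjective. With respect to the decomposition of the moving chains into loop components, $d$ is block triangular. The matrix units of $S_t$ and of $S_{t'}\subseteq S_t$ identify each diagonal block with $d_{\lambda_i,\mu_i}$. This proves the claim.

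\medskip
We first treat the case $t'=t$ and $\mu_i=\lambda_i$, in which we identify $C'$ with $C$ by a matrix unit. Let $f$ be the last entry of $W_{t+1}(C)$ outside $\image d_{\lambda_i,\lambda_i}$. We may assume that $f$ is independent of $i$. Let $U$ be the span of the later entries of $W_{t+1}(C)$. The condition $f\notin U+\image d_{\lambda,\lambda}$ is constructible, so it holds for almost all $\lambda$. For such $\lambda$ and for $\nu\in\Bbbk$, consider the matrices $x_C+\lambda e+\nu f$.

By Lemma \ref{lem:full}, a morphism between two of them has the form $c1_C+\phi$ with $c\in\Bbbk$ and $\phi\in J_t(C)$. Hence they are indecomposable. If $c\neq0$, the lemma also shows that the two values of $\lambda$ agree, and then $c(\nu-\tilde\nu)f\in d_{\lambda,\lambda}\phi+U$ gives $\nu=\tilde\nu$. We have found a two-parameter family, a contradiction.

In all remaining cases, after discarding finitely many $i$, the number $\lambda_i$ is not an eigenvalue of the loop block of step $t$ on $Z'$. The description of $\Gamma_{t+1}$ after \eqref{eq:gamma} then gives $\Gamma_{t+1}(Z,Z')=J_t(Z,Z')$.

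\begin{description}
\item[Claim 2] We have $W_{t+1}(C,C')=\image d_{\lambda_i,\mu_i}+W_r(C,C')$.
\end{description}
Let $t<s<r$. If $B_s(Z,Z')\neq0$, then step $s$ is a regularisation by the choice of $r$. Hence each element of $B_s(Z,Z')$ is congruent modulo $W_{s+1}$ to $[x_s,\phi]$, and thus to $[x_r,\phi]$, for some $\phi\in J_s(Z,Z')\subseteq J_t(Z,Z')$. It follows that $W_{t+1}(Z,Z')=\image d+W_r(Z,Z')$. Now multiply by $1_{C'}$ on the left and by $1_C$ on the right. By the choice of $C$ and $C'$, we have $1_{C'}(d\phi)1_C=d_{\lambda_i,\mu_i}(1_{C'}\phi1_C)$, and the claim follows.

\medskip
By the two claims, the last entry $f$ of $W_{t+1}(C,C')$ outside $\image d_{\lambda_i,\mu_i}$ exists and lies in $W_r$. Again we may assume that it is independent of $i$, and we let $U$ be the span of the later entries of $W_{t+1}(C,C')$. Consider the set of those $(\lambda,\mu)$ for which $f\notin U+\image d_{\lambda,\mu}$ and $\lambda$ is not an eigenvalue of the loop block of $x_{C'}+\mu e'$ in step $t$. It is constructible and contains all $(\lambda_i,\mu_i)$. So it contains a smooth irreducible affine curve $\bS$, locally closed in $\Bbbk^2$, on which $\lambda$ is not constant. If $Z'$ is constant, we take $\bS$ inside the line $\mu=0$. After shrinking $\bS$, there is a regular family $(\eta_s)_{s\in\bS}$ of linear forms on $W_{t+1}(C,C')$ such that $\eta_s(f)=1$ and $\eta_s$ vanishes on $U+\image d_s$.

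Let $L$ and $L'$ be operators on vector spaces $T$ and $T'$. The space $H=\Hom(T,T')$ is a $\Bbbk[\lambda,\mu]$-module, where $\lambda$ acts by composition with $L$ and $\mu$ by composition with $L'$. For $\xi\in H$, consider the matrix
\[y=\begin{pmatrix}x_C\otimes1+e\otimes L&0\\ f\otimes\xi&x_{C'}\otimes1+e'\otimes L'\end{pmatrix}\qquad\text{on}\qquad (1_CP\otimes T)\oplus(1_{C'}P\otimes T').\]
By Lemma \ref{lem:full}, among matrices of this form the isomorphism class of $y$ determines the eigenvalues of its loop block in step $t$. So it determines those of $L$ up to finitely many choices. Assume that $L$ has no eigenvalue in common with the loop block of $y_{22}$ in step $t$. Let $\tilde y$ be defined by the same $L,L'$ and by $\tilde\xi\in H$.

\begin{description}
\item[Claim 3] Every morphism $g\colon y\to\tilde y$ is congruent modulo $\fn$ to $(1_C\otimes a)\oplus(1_{C'}\otimes a')$, where $aL=La$, where $a'L'=L'a'$ if $Z'$ is not constant, and where
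\begin{equation}\label{eq:star}
a'\xi=\tilde\xi a\qquad\text{in}\qquad H\otimes_{\Bbbk[\lambda,\mu]}\mathcal{O}(\bS).
\end{equation}
\end{description}
By Lemma \ref{lem:full} and the assumption on eigenvalues, $g_{12}$ and $g_{21}$ lie in $J_t$, and $g_{11}\in1_C\otimes a+J_t$ with $aL=La$. The lower right corner of $gy=\tilde yg$ reads $[g_{22},y_{22}]=(f\otimes\tilde\xi)g_{12}\in W_r$. Applying Lemma \ref{lem:full} at stage $t'$ gives $g_{22}\in1_{C'}\otimes a'+J_{t'}$, and it gives $a'L'=L'a'$ if $t'<r$. The lower left corner now reads
\[f\otimes(a'\xi-\tilde\xi a)\equiv y_{22}g_{21}-g_{21}y_{11}\pmod{U\otimes H}.\]
The right hand side is the image of $g_{21}$ under the map obtained from $d_{\lambda,\mu}$ by tensoring with $H$ over $\Bbbk[\lambda,\mu]$. Applying $\eta$ yields \eqref{eq:star}.

\medskip
In particular, $y$ is indecomposable if for each of its endomorphisms the operator $a\oplus a'$ has only one eigenvalue.

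Suppose that $Z'$ is constant. Take $T=\Bbbk^2$, $T'=\Bbbk$, $L'=0$, $\xi=(1\;\,1)$, and let $L$ be diagonal with two different eigenvalues from $\bS$. For an endomorphism, $a$ is diagonal and \eqref{eq:star} makes it equal to the scalar $a'$. We obtain a two-parameter family, a contradiction.

Finally, suppose that $Z'$ is a moving chain. Take
\[T=\Bbbk[z]/(z^6)\oplus\Bbbk[z]/(z^8)\oplus\Bbbk[z]/(z^2)\oplus\Bbbk[z]/(z^4),\qquad T'=\bigoplus_{j=1}^4\Bbbk[z]/(z^{2j}),\]
and for $s\in\bS$ put $L=\lambda(s)+z$ and $L'=\mu(s)+z$. After shrinking $\bS$, one of the two coordinates $\lambda,\mu$, say $\zeta$, has nowhere vanishing differential on $\bS$. Then $\mathcal{O}(\bS)/\mathfrak{m}_s^2=\Bbbk[\epsilon]$, where $\epsilon$ is the class of $\zeta-\zeta(s)$. Let $h_{jl}\in H=T'\otimes T^*$ be the product of a generator of the $j$-th summand of $T'$ and a generator of the $l$-th summand of $T^*$. These elements identify $H\otimes_{\Bbbk[\lambda,\mu]}\Bbbk[\epsilon]$ with $M_4(\Bbbk[\epsilon])$. For $\nu\in\Bbbk$, put
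\[\xi_\nu=h_{11}+h_{22}+h_{33}+h_{44}+(\zeta-\zeta(s))(h_{31}+h_{32}+h_{41}+\nu h_{42}).\]
Its image is $1+\epsilon\left(\begin{smallmatrix}0&0\\ \Xi_\nu&0\end{smallmatrix}\right)$ with $\Xi_\nu=\left(\begin{smallmatrix}1&1\\1&\nu\end{smallmatrix}\right)$.

For $m\geq n+2$, every homomorphism $\Bbbk[z]/(z^n)\to\Bbbk[z]/(z^m)$ is divisible by $z^2$. Hence $a'$ acts on $M_4(\Bbbk[\epsilon])$ from the left by an upper triangular matrix. Likewise, $a$ acts from the right by a matrix which vanishes in the lower left $2\times2$ block and in positions $(1,2)$ and $(3,4)$. Modulo $\epsilon$, equation \eqref{eq:star} says that these two matrices agree. So their diagonal $2\times2$ blocks become diagonal matrices $D_1$ and $D_2$, whose entries are the eigenvalues of $a$ and of $a'$. The coefficient of $\epsilon$ in the lower left block of \eqref{eq:star} gives $D_2\Xi_\nu=\Xi_{\tilde\nu}D_1$. Therefore $D_1=D_2$ is a scalar $c$, and $c\nu=c\tilde\nu$. Thus $y$ is indecomposable, and its isomorphism class determines $(s,\nu)$ up to finitely many choices. This is again a two-parameter family, and the proof is complete.
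\end{proof}

\subsection{Moving entries to a loop}\label{sec:ports}
We fix a run on $P$, a loop step $t$, and one of its loop components $C$. Let the loop entry $e$ of $C$ go from the point $u$ to the point $v$.

\begin{cor}\label{cor:split}
Let $y\in x_t+W_t$, and suppose that its loop block has a simple eigenvalue $\lambda\notin\Sigma$. Then there is an idempotent $\pi\in\Gamma_t$ commuting with $y$ whose image in $S_t$ is the spectral projection for $\lambda$. For every such $\pi$, the summand of $(P,y)$ which it defines is isomorphic to $(1_CP,\,x_t(C)+\lambda e)$.
\end{cor}

\begin{proof}
Apply the algorithm to $y$, starting at stage $t$. The result is $gyg^{-1}$ for a unit $g$ of $\Gamma_t$. The Jordan chain for $\lambda$ is a single loop component $Z$. By Proposition \ref{prop:generic}, it remains a component until the end and receives no further non-zero entries. So $\pi=g^{-1}1_Zg$ is as required, since $Z$ and $C$ are identified by a matrix unit of $S_t$. Any two choices of $\pi$ agree modulo a nilpotent ideal of $\End(P,y)$ and hence are conjugate.
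\end{proof}

The next lemma holds whatever the eigenvalue at $C$ is.

\begin{lem}\label{lem:port}
Let $Y$ be a union of components of stage $t$ which is disjoint from $C$. Let $y_C\in x_t(C)+W_t(C)$ and $y_Y\in x_t(Y)+W_t(Y)$.
\begin{enumerate}[(i)]
\item For each $f\in W_{t+1}(C,Y)$, there is $\phi\in J_t(C,Y)$ with $f+\phi y_C-y_Y\phi\in V1_u$.
\item For each $f\in W_{t+1}(Y,C)$, there is $\psi\in J_t(Y,C)$ with $f+\psi y_Y-y_C\psi\in 1_vV$.
\end{enumerate}
\end{lem}

\begin{proof}
We prove (i); the proof of (ii) is dual. Let $Y'$ be the complement of $C\cup Y$, and put $y=(y_C+\kappa e)+y_Y+f+x_t(Y')$. Choose $\kappa\in\Bbbk$ so that the eigenvalue of the loop block at $C$ is simple and lies outside $\Sigma$. Corollary \ref{cor:split} gives an idempotent $\pi\equiv1_C$ modulo $J_t$ which commutes with $y$.

No entry of $y$ enters $C$, so $1_C$ is a morphism $(P,y)\to(1_CP,y_C+\kappa e)$. It restricts to an isomorphism on $\pi P$. Hence it has a section $\sigma\in1_C+J_t1_C$ with $y\sigma=\sigma(y_C+\kappa e)$. Put $\phi=-1_Y\sigma$. Multiplying the last equation by $1_Y$ gives $f+\phi y_C-y_Y\phi=-\kappa\phi e$, and this lies in $V1_u$.
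\end{proof}

\section{Cutting matrices}\label{sec:cutting}

In this section, we prove Theorem \ref{thmD}. We first cut a component all of whose loops are small (Section \ref{sec:small}) and then reduce to that case (Section \ref{sec:large}).

We keep the assumptions of the theorem, normalise $w(P)=1$, and write $w(Z)=w(1_ZP)$. We may assume that $x=x_N$ is a canonical form. A set of points is \emphbf{balanced} if its weight lies in $[\frac14,\frac34]$. Let $r$ be the first loop step whose loop components have weight at least $\frac14$, and put $r=N$ if there is none.

\subsection{Components with small loops}\label{sec:small}

\begin{prop}\label{prop:cut}
Let $Z$ be a component of stage $r$ with $w(Z)>\frac34$. Then there are a matrix $\tilde x\in V(Z)$, an element $g\in1_Z+\fn(Z)$, and a partition $Z=E\sqcup F$ with $E$ balanced, such that
\[g^{-1}\tilde xg\equiv x_r(Z)\pmod{W_r}\]
and $\tilde x(E,F)+\tilde x(F,E)$ has rank at most $4$.
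\end{prop}

\begin{proof}
Consider the subsets of $Z$ which are single points or loop components of steps before $r$. Any two of them are nested or disjoint. We call the maximal ones \emphbf{clusters}. They partition $Z$, and each has weight less than $\frac14$.

Every entry occurring in $x_r(Z)$ which joins two different clusters is a link. If it was created in step $s$, then each of these two clusters is contained in a component of stage $s$. Since the links of a step join the previous components without forming cycles, the clusters and the links between them form a tree.

Let $C$ be a centroid of this weighted tree, so that each branch at $C$ has weight at most $\frac12w(Z)\leq\frac12$. Number the branches $Y_1,Y_2,\dots$ in the order in which their links to $C$ were created, breaking ties arbitrarily. Let $j$ be minimal such that
\[E=C\cup Y_1\cup\dots\cup Y_j\]
has weight at least $\frac14$. Then $E$ is balanced. Put $F=Z\setminus E$. If $C$ is a single point, take $\tilde x=x_r(Z)$. The entries between $E$ and $F$ then lie in $V1_C+1_CV$, so they form a matrix of rank at most $2$.

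Otherwise, let $t<r$ be the last step of which $C$ is a loop component, and let its loop entry go from $u$ to $v$. For $t<s\leq r$, let $Z_s$ be the component of stage $s$ containing $C$. By the maximality of $C$ and of $t$, the set $Z_s$ is not a loop component of step $s$ for any $t<s<r$. We inductively construct matrices $\tilde x_s\in V(Z_s)$ with the following properties.
\begin{enumerate}[(a)]
\item There is $g_s\in1_{Z_s}+\fn(Z_s)$ with $g_s^{-1}\tilde x_sg_s\equiv x_s(Z_s)$ modulo $W_s$.
\item We have $\tilde x_s(C)=x_{t+1}(C)$. For the branches which meet $Z_s$, there are elements $\alpha_i\in1_vV1_{Y_i}$, $\beta_i\in1_{Y_i}V1_u$, $\phi_i\in\Lambda(C,Y_i)$, and $\psi_i\in\Lambda(Y_i,C)$ such that
\[\tilde x_s(Y_i,C)=\alpha_i,\qquad \tilde x_s(C,Y_i)=\beta_i,\]
\[\tilde x_s(Y_h,Y_i)=\phi_i\alpha_h,\qquad \tilde x_s(Y_i,Y_h)=-\beta_h\psi_i\qquad\text{for }h<i.\]
\end{enumerate}

The component $Z_{t+1}$ is a Jordan chain. At most one of its links leaves $C$, starting at $u$, and at most one enters $C$, ending at $v$. So we can take $\tilde x_{t+1}=x_{t+1}(Z_{t+1})$, with all $\phi_i$ and $\psi_i$ zero.

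Let $t<s<r$, and suppose first that $Z_{s+1}=Z_s$. We keep $\tilde x_s$. If $B_s(Z_s)=0$, then (a) still holds. Otherwise step $s$ is a regularisation, since it is not a loop at $Z_s$. In that case, multiplying $g_s$ by a suitable element of $1_{Z_s}+J_s(Z_s)$ restores (a).

Now suppose that $Z_{s+1}\neq Z_s$. Then step $s$ is an edge, and $Z_{s+1}=Z_s\cup Y$, where a component $Y$ is attached by one link $f\in W_{t+1}$. Put
\[y=\tilde x_s+x_s(Y)+f.\]
The block $B_s$ has no entry inside $Z_s$, and $f$ is its only entry between $Z_s$ and $Y$. Since $\fn$ moves entries to later ones, $y$ satisfies (a) at stage $s+1$ with $g_s+1_Y$. If neither end of $f$ lies in $C$, then $Y$ is added to an existing branch, and $\tilde x_{s+1}=y$ also satisfies (b).

If $f$ goes from $C$ to $Y$, then $Y$ starts a new branch $Y_i$, and the branches meeting $Z_s$ are the $Y_h$ with $h<i$. By Lemma \ref{lem:port}(i), there is $\phi_i\in J_t(C,Y)$ such that
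\[\beta_i:=f+\phi_ix_{t+1}(C)-x_s(Y)\phi_i\in V1_u.\]
As $y$ has no entries from $Y$ to $Z_s$, we obtain
\[\tilde x_{s+1}:=(1+\phi_i)y(1-\phi_i)=\tilde x_s+x_s(Y)+\beta_i+\sum_{h<i}\phi_i\alpha_h.\]
This satisfies (b) with $\alpha_i=0$ and $\psi_i=0$, and it satisfies (a) because $\phi_i\in\fn$. If $f$ goes from $Y$ to $C$, we use Lemma \ref{lem:port}(ii) instead. It provides $\psi_i$ with $\alpha_i:=f+\psi_ix_s(Y)-x_{t+1}(C)\psi_i\in1_vV$, and
\[\tilde x_{s+1}:=(1+\psi_i)y(1-\psi_i)=\tilde x_s+x_s(Y)+\alpha_i-\sum_{h<i}\beta_h\psi_i\]
satisfies (a) and (b) with $\beta_i=0$ and $\phi_i=0$. This completes the construction.

Put $\tilde x=\tilde x_r$. Every branch in $E$ precedes every branch in $F$. Hence (b) gives
\[\tilde x(E,F)+\tilde x(F,E)=\sum_{i>j}\alpha_i+\sum_{i>j}\beta_i+\Big(\sum_{i>j}\phi_i\Big)\Big(\sum_{h\leq j}\alpha_h\Big)-\Big(\sum_{h\leq j}\beta_h\Big)\Big(\sum_{i>j}\psi_i\Big).\]
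Each of the four terms factors through the indecomposable object $1_vP$ or $1_uP$.
\end{proof}

\subsection{Large loops}\label{sec:large}

\begin{proof}[Proof of Theorem \ref{thmD}]
Suppose first that $r=N$. Then $x$ is the direct sum of its components. If all of them have weight at most $\frac34$, some union of them is balanced, and we take $y=0$. Otherwise one of them, say $Z$, has weight greater than $\frac34$. Since $W_N=0$, Proposition \ref{prop:cut} gives $x(Z)\cong\tilde x$. So a perturbation of rank at most $4$ splits off a summand on the balanced set $E$.

Now suppose that $r<N$. Let $Z$ be a loop component of step $r$, with loop entry $e$. The loop block of $x$ is upper triangular. So, for suitable $\kappa$, the diagonal coefficient $\lambda$ of $x+\kappa e$ at $e$ is a simple eigenvalue of its loop block outside $\Sigma$. By Corollary \ref{cor:split},
\[(P,x+\kappa e)\cong(1_ZP,\,x_r(Z)+\lambda e)\oplus(P',x')\]
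for some $(P',x')$. If $w(Z)\leq\frac34$, then $Z$ is balanced and we are done.

Otherwise, let $\tilde x$ and $g$ be as in Proposition \ref{prop:cut}. Choose $\kappa'$ so that $g^{-1}\tilde xg+\kappa'e$ has coefficient $\lambda$ at $e$. As $w(Z)>\frac12$, there is no other loop component in step $r$. Apply Corollary \ref{cor:split} with $\pi=1_Z$ to the sum of this matrix and the restriction of $x_r$ to the complement of $Z$. It shows that
\[x_r(Z)+\lambda e\cong g^{-1}\tilde xg+\kappa'e.\]
We have perturbed $x$ by $\kappa e$. We now remove $\kappa'e$, and then the entries of $\tilde x$ between $E$ and $F$. The total perturbation has rank at most $1+1+4$, and it splits off a summand on the balanced set $E$.
\end{proof}

\section{Cuts of modules and amenability}\label{sec:main}

In this section, we recall the notions of tameness and wildness for modules and treat the wild case by counting parameters (Section \ref{sec:wild}). We then prove Theorem \ref{thmA} (Section \ref{sec:algebras}), Theorem \ref{thmB} (Section \ref{sec:bocses}), and Theorem \ref{thmC} (Section \ref{sec:fields}).

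\subsection{Tame and wild categories}\label{sec:wild}
Let $\mathcal{C}$ be $\modu A$, or $\cF(\Delta)$ for a quasi-hereditary algebra $A$. The category $\mathcal{C}$ is \emphbf{tame} if, for each $d$, its indecomposables of dimension $d$ occur among the fibres of finitely many bimodules which are free of finite rank over localisations of $\Bbbk[z]$. For $\modu A$, one can use $\Bbbk[z]$ itself. Finite type counts as tame. The category is \emphbf{wild} if there is an $A$-$\Bbbk\langle z_1,z_2\rangle$-bimodule $G$, free of finite rank on the right, such that $G\otimes-$ takes values in $\mathcal{C}$, preserves indecomposability, and reflects isomorphism of objects. Exactly one of the two holds, by \cite{Dro80, CB88} for $\modu A$ and by \cite[Theorem 1.3]{BPS} for $\cF(\Delta)$. Both properties of $\modu A$ pass to $A^{\op}$.

A tame category contains no two-parameter family of modules. Otherwise, consider the isomorphic pairs consisting of a member of the family and a member of one of the finitely many curves. This constructible set would map onto a surface, and it would map to a curve with finite fibres.

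Call a module of dimension $d$ \emphbf{$\varepsilon$-split} if it has a submodule of codimension at most $\varepsilon d$ whose indecomposable summands have dimension at most $\varepsilon d$. The next proof is a variant of the usual count of parameters, cf.\ \cite{Pen91}.

\begin{prop}\label{prop:wild}
\begin{enumerate}[(i)]
\item If $\mathcal{C}$ is wild, there is $\varepsilon>0$ such that $\mathcal{C}$ contains modules of arbitrarily large dimension which are not $\varepsilon$-split.
\item The same holds for $\modu A$ if $A$ is an algebra over a perfect field $k$ and $A\otimes_k\overline{k}$ is wild.
\end{enumerate}
\end{prop}

\begin{proof}
Put $a=\dim A$. In a suitable basis, an $\varepsilon$-split module is given by $a$ matrices having one of at most $2^d$ block shapes, and each shape has at most $2\varepsilon d^2$ free coefficients.

The bimodule $G$, say of rank $\rho$, is defined over a finite extension $k'$ of $k$, say of degree $l$. In (i), we take $k'=k=\Bbbk$. A pair $p\in M_m(k')^2$ gives a module $G_p$ over $A\otimes k'$. We regard it as an $A$-module of dimension $d=l\rho m$. Choose $\varepsilon<1/(2al\rho^2)$, so that $2a\varepsilon d^2<lm^2$.

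Suppose that $k$ is infinite. The $G_p$ form a family over an affine space of dimension $2lm^2$ defined over $k$. Over $\overline{k}$, it is the family $(p_\sigma)\mapsto\bigoplus_\sigma G^\sigma_{p_\sigma}$, where $\sigma$ runs through the $l$ embeddings of $k'$. By the Krull--Schmidt theorem, each isomorphism class has a preimage of dimension at most $lm^2$. So the $\varepsilon$-split members lie in a constructible set of dimension at most $lm^2+2a\varepsilon d^2<2lm^2$. Some $k$-rational point lies outside this set.

Suppose that $k$ has $q$ elements. There are at most $2^dq^{2a\varepsilon d^2}$ isomorphism classes of $\varepsilon$-split modules. If $G_p\cong M$, then $G_p\otimes_{k'}\overline{k}$ is a summand of $M\otimes_k\overline{k}$. By the Noether--Deuring theorem, this leaves at most $2^d$ conjugacy classes for $p$, and hence at most $2^dq^{lm^2}$ values of $p$. For large $m$, the product of the two bounds is smaller than the number $q^{2lm^2}$ of all pairs.
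\end{proof}

\subsection{Modules over algebras}\label{sec:algebras}

\begin{proof}[Proof of Theorem \ref{thmA}]
(i) Consider the bimodule problem with $\cK=\proj A\times\proj A$ and $\cN((P_1,P_0),(Q_1,Q_0))=\Hom_A(P_1,Q_0)$. With finitely many exceptions, its indecomposable matrices are the minimal projective presentations of the indecomposable modules. On a suitable open subset of a two-parameter family of matrices, the cokernels would form a two-parameter family of modules. So the problem is tame. Let $w(P_1,P_0)=g(P_0)$.

If $g(M)\leq12$, take $L=M$. Otherwise, apply Theorem \ref{thmD} to a minimal presentation $x\colon P_1\to P_0$ of $M$. We obtain $y$ such that $x+y$ is a direct sum of two maps. Let $\pi_1$ and $\pi_2$ be the corresponding projections of $P_0$. The map $y$ factors through a direct sum of six indecomposable projectives, so its image lies in a submodule $U\subseteq P_0$ with $g(U)\leq6$. Put $U'=\pi_1U\oplus\pi_2U$. This contains $U$, and hence
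\[P_0/(\image x+U')=P_0/(\image(x+y)+U')=M_1\oplus M_2,\]
where $M_i$ is a quotient of $\pi_iP_0$. The image $L$ of $U'$ in $M$ is a cut with $g(L)\leq12$.

(ii) Suppose that the assertion fails for every $\gamma>0$. Then for each $\gamma$ there is a constant $c$ such that every module $M$ has a cut with $g(L)\leq\gamma g(M)+c$. Note that $g(M_1)+g(M_2)\leq g(M)$ for any cut. Cutting all pieces $j$ times in succession, we find $L\subseteq M$ with $g(L)\leq j\gamma g(M)+2^jc$ such that $M/L$ is a direct sum of modules $M'$ with $g(M')\leq(\frac34)^jg(M)$. For any module $X$, we have $g(X)\leq\dim X\leq g(X)\dim A$. Given $\varepsilon>0$, choose first $j$ large and then $\gamma$ small. It follows that the duals of all sufficiently large $A$-modules are $\varepsilon$-split. This contradicts Proposition \ref{prop:wild} for $A^{\op}$.
\end{proof}

We now iterate cuts, as is done for separators of graphs in \cite{LT80}.

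\begin{cor}\label{cor:amenable}
Let $A$ be tame and $a=\dim A$. Then $A$ is of amenable representation type with $L_\varepsilon=48a^2/\varepsilon$.
\end{cor}

\begin{proof}
Put $K=48a/\varepsilon$. We claim that if $g(M)\leq h$ for a real number $h>K/4$, then there is $L\subseteq M$ with $g(L)\leq12(4h/K-1)$ such that $M/L$ is a direct sum of modules $M'$ with $g(M')\leq K$.

If $g(M)\leq K$, take $L=0$. Otherwise, choose a cut as in Theorem \ref{thmA}(i). There are real numbers $h_i\geq\max(g(M_i),g(M)/4)$ with $h_1+h_2=g(M)$. By induction on $g(M)$, the claim holds for $M_i$ and $h_i$. So we need at most $12+12(4g(M)/K-2)$ generators in total, which proves the claim.

For $g(M)>K$, we take $h=g(M)$ and obtain $\dim L\leq48a\,g(M)/K\leq\varepsilon\dim M$. The summands of $M/L$ have dimension at most $aK$. Applying this to $A^{\op}$ and dualising gives the corollary.
\end{proof}

\begin{rmk}
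The order $1/\varepsilon$ is optimal already for the Kronecker algebra. A submodule of an indecomposable preprojective module which has $j$ indecomposable summands has codimension at least $j-1$, as one sees by comparing defects. We do not claim that the constant $12$ in Theorem \ref{thmA} is optimal.
\end{rmk}

\subsection{Directed bocses}\label{sec:bocses}
Let $R$ be quasi-hereditary with standard modules $\Delta(\mathtt{1}),\dots,\Delta(\tn)$. Thus $\End(\Delta(\ti))=\Bbbk$, we have $\Hom(\Delta(\ti),\Delta(\tj))=0$ for $\ti>\tj$, and $\Ext^1(\Delta(\ti),\Delta(\tj))=0$ for $\ti\geq\tj$. Let $\cF_\ti$ be the category of modules filtered by $\Delta(\ti),\dots,\Delta(\tn)$. It is closed under direct summands, see \cite{DR92}. Since a directed bocs may have relations, we cannot perturb its modules freely. We therefore add one standard module at a time, as in the theory of one-point extensions; a related induction is used in \cite{BPS}.

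Each $M\in\cF_\ti$ is the middle term of an exact sequence
\begin{equation}\label{eq:layer}
0\to M'\to M\to\Delta(\ti)\otimes T\to0,
\end{equation}
where $M'\in\cF_{\ti+1}$ and $T$ is a vector space. Its class is a linear map $x\colon T\to\Ext^1(\Delta(\ti),M')$. This is a matrix for the bimodule problem
\[\cK=\add\Delta(\ti)\times\cF_{\ti+1},\qquad\cN((D,Y),(D',Y'))=\Ext^1(D,Y').\]
Since $\Hom(\cF_{\ti+1},\Delta(\ti))=0$, the assignment $M\mapsto x$ is a full and dense functor whose kernel has square zero. So it preserves and reflects isomorphism and indecomposability. Choosing cocycles linearly turns a family of matrices into a family of modules. Hence the bimodule problem is tame if $\cF(\Delta)$ is.

\begin{lem}\label{lem:four}
If $\cF(\Delta)$ is tame, then $\dim\Ext^1(\Delta(\ti),X)\leq4$ for each indecomposable $X\in\cF_{\ti+1}$.
\end{lem}

\begin{proof}
Choose a basis $u_1,u_2,\dots$ of this space such that $\rad\End(X)$ sends each basis vector into the span of the later ones. Suppose that there are at least five of them. Let $v_1,\dots,v_5$ be the vectors $(1,0)$, $(0,1)$, $(1,1)$, $(1,\kappa)$, $(1,\nu)$ in $\Bbbk^2$, with $\kappa$ and $\nu$ chosen so that they span five different lines. Let $T=\Bbbk^5$ and $M'=X\otimes\Bbbk^2$, and let $x$ send the $j$-th basis vector to $u_j\otimes v_j$.

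Consider a morphism between two such matrices, given by $a\in\End(T)$ and $g\in\End(M')$. Let $\overline{g}\in M_2(\Bbbk)$ be the class of $g$ modulo the radical. Comparing coefficients of the $u_j$ shows that $a$ is triangular and that $\overline{g}v_j=a_{jj}\tilde v_j$. Thus $\overline{g}$ is a scalar $c$ and all $a_{jj}$ equal $c$. If $c\neq0$, the two pairs $(\kappa,\nu)$ agree. So we have a two-parameter family, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
(i) We show by descending induction on $\ti$ that each $M\in\cF_\ti$ has a $\Delta$-cut of size at most $48+4(\tn-\ti)$. We may assume that $\ell(M)>48$, since otherwise the zero submodule will do. Write $M$ as in \eqref{eq:layer}, and use $\ell$ as the weight.

Suppose first that all indecomposable summands of $M'$ have weight less than $\frac14\ell(M)$. Theorem \ref{thmD} gives $y$ and decompositions $T=T_1\oplus T_2$ and $M'=M_1'\oplus M_2'$ with respect to which $x+y$ is diagonal. By Lemma \ref{lem:four}, the linear map $y$ has rank at most $24$. So $(T_1\cap\ker y)\oplus(T_2\cap\ker y)$ has codimension at most $48$ in $T$, and $x$ is diagonal on it. Its preimage in $M$ is a $\Delta$-cut of size at most $48$.

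Otherwise, $M'=X\oplus X'$ with $X$ indecomposable and $\ell(X)\geq\frac14\ell(M)$. In particular, $\ti<\tn$. The kernel of the component $T\to\Ext^1(\Delta(\ti),X)$ of $x$ has codimension at most $4$. Its preimage in $M$ has the form $X\oplus N'$ with $N'\in\cF_\ti$. If $\ell(X)\leq\frac34\ell(M)$, this is a $\Delta$-cut. If not, use the induction hypothesis to choose a $\Delta$-cut $X_1\oplus X_2$ of $X$ with $\ell(X_1)\leq\ell(X_2)$. Then
\[\ell(X_1\oplus N')\leq\ell(M)-\tfrac12\ell(X)\leq\tfrac34\ell(M).\]
So $(X_1\oplus N')\oplus X_2$ is a $\Delta$-cut of $M$, and its size exceeds that of the cut of $X$ by at most $4$.

(ii) The proof of Theorem \ref{thmA}(ii) applies with $\ell$ in place of $g$ and with submodules in place of quotients. If the assertion failed for every $\gamma$, it would show that for each $\varepsilon>0$ all sufficiently large modules in $\cF(\Delta)$ are $\varepsilon$-split. This contradicts Proposition \ref{prop:wild}(i).
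\end{proof}

\subsection{Change of field}\label{sec:fields}
In this subsection, $A$ is an algebra over an arbitrary field $k$. The following lemma is close in spirit to the results on generic homomorphisms in \cite{CB96}.

\begin{lem}\label{lem:hall}
Let $X$ and $M$ be $A$-modules such that $X^{r\nu}$ embeds into $M^r$, where $r\geq1$ and $n:=\nu-\dim X-1\geq0$. Then $X^n$ embeds into $M$.
\end{lem}

\begin{proof}
Put $\mathcal{H}=\Hom_A(X,M)$. For a subspace $X'\subseteq X$, the embedding sends $(X')^{r\nu}$ into $(\mathcal{H}X')^r$. Hence $\dim\mathcal{H}X'\geq\nu\dim X'$, and the same holds over $\overline{k}$.

Let $z\in X^n$, and suppose that its components span a subspace $X'$ of dimension $\rho\geq1$. Evaluation at $z$ maps $\mathcal{H}^n=\Hom_A(X^n,M)$ onto $\mathcal{H}X'$. So the maps which kill $z$ form a subspace of codimension at least $\nu\rho$. The elements $z$ with given $\rho$ are the matrices of rank $\rho$ and size $\dim X\times n$. They form a variety of dimension at most $\rho(\dim X+n)=\rho(\nu-1)$, and over a field with $q$ elements there are at most $q^{\rho(\nu-1)}$ of them.

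If $k$ is infinite, the non-injective maps therefore lie in a proper closed subset of $\mathcal{H}^n$. If $k$ has $q$ elements, their proportion is at most $\sum_{\rho=1}^{\dim X}q^{-\rho}<1$. In both cases, there is an injective map.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
If $A\otimes\overline{k}$ is not tame, then it is wild, and $A$ is not amenable by Proposition \ref{prop:wild}(ii). The last assertion of the theorem is Corollary \ref{cor:amenable}. It remains to assume that $A\otimes\overline{k}$ is tame and to prove that $A$ is amenable.

Fix $0<\varepsilon<\frac15$, and let $L_\varepsilon$ be the bound of Corollary \ref{cor:amenable} for $A\otimes\overline{k}$. The indecomposable $A\otimes\overline{k}$-modules of dimension at most $L_\varepsilon$ are fibres of finitely many bimodules over $\overline{k}[z]$. These are defined over a finite extension $k'$ of $k$. So they come from $A$-$k'[z]$-bimodules $G_1,\dots,G_s$ which are free of finite rank over $k'[z]$.

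Let $M$ be an $A$-module of dimension $d$. The submodule of $M\otimes\overline{k}$ given by Corollary \ref{cor:amenable}, together with its decomposition into fibres, is defined over a finite extension of $k'$. Let $r$ be its degree over $k$. Restricting scalars to $k$, we find a submodule
\[\bigoplus_{j=1}^sG_j\otimes_{k'[z]}T_j\subseteq M^r\]
of dimension at least $(1-\varepsilon)rd$, where the $T_j$ are finite dimensional $k'[z]$-modules.

We next reduce to a bounded number of isomorphism classes of summands. Fix bases of the $G_j$, and let $\delta$ bound the degrees of the polynomials describing the action of $A$. Choose positive integers $h\geq\delta/\varepsilon$ and $D\geq(h+\delta)/\varepsilon$. Let $X_j\subseteq G_j$ be the $A$-submodule generated by the elements of degree less than $h$. All its elements have degree less than $h+\delta$.

Decompose each $T_j$ according to its invariant factors $p$. These form a chain under divisibility, so at most $D$ different ones have degree at most $D$. If $\deg p>D$, then the submodules $X_jz^{i(h+\delta)}$ with $0\leq i<\lfloor\deg p/(h+\delta)\rfloor$ map isomorphically onto independent submodules of $G_j/G_jp$. They account for a proportion of at least $(1-\varepsilon)^2$ of its dimension. Consequently, there is a number $\kappa$, depending only on $A$ and $\varepsilon$, such that $M^r$ contains a submodule
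\[\bigoplus_{i=1}^{\kappa}Y_i^{m_i},\qquad\dim Y_i\leq\kappa,\]
of dimension at least $(1-3\varepsilon)rd$.

Suppose that $d\geq\kappa^2/\varepsilon$. Put $\nu=\lfloor\varepsilon d/\kappa^2\rfloor$ and $X=\bigoplus_iY_i^{\lfloor m_i/(r\nu)\rfloor}$. Then $X^{r\nu}$ embeds into $M^r$, and
\[(1-4\varepsilon)d\leq\nu\dim X\leq d.\]
In particular, $\dim X\leq2\kappa^2/\varepsilon$. For large $d$, Lemma \ref{lem:hall} embeds $X^{\nu-\dim X-1}$ into $M$, and this submodule has dimension at least $(1-5\varepsilon)d$. It is a direct sum of modules of dimension at most $\kappa$. How large $d$ has to be depends only on $A$ and $\varepsilon$, and for modules of smaller dimension there is nothing to prove. Hence $A$ is of amenable representation type.
\end{proof}

\begin{thebibliography}{CCWX26}

\bibitem[Bel00]{Bel00}
Genrich R. Belitski\u\i.
\newblock Normal forms in matrix spaces.
\newblock {\em Integral Equations and Operator Theory}, 38(3):251--283, 2000.

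\bibitem[BPS]{BPS}
Raymundo Bautista, Efr\'en P\'erez, and Leonardo Salmer\'on.
\newblock Tame and wild theorem for the category of filtered by standard modules.
\newblock arXiv:1706.07386.

\bibitem[CB88]{CB88}
William Crawley-Boevey.
\newblock On tame algebras and bocses.
\newblock {\em Proceedings of the London Mathematical Society (3)}, 56(3):451--483, 1988.

\bibitem[CB90]{CB90}
William Crawley-Boevey.
\newblock Matrix problems and Drozd's theorem.
\newblock In {\em Topics in algebra, Part 1}, volume 26 of {\em Banach Center Publications}, pages 199--222. PWN, Warsaw, 1990.

\bibitem[CB96]{CB96}
William Crawley-Boevey.
\newblock On homomorphisms from a fixed representation to a general representation of a quiver.
\newblock {\em Transactions of the American Mathematical Society}, 348(5):1909--1919, 1996.

\bibitem[CCWX26]{CCWX26}
Liang Chen, Zhenxian Chen, Yongyi Wen, and Weiheng Xia.
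\newblock Auslander--Reiten translation and the representation dimension of tame algebras.
\newblock arXiv:2611.41684, 2026.

\bibitem[DR92]{DR92}
Vlastimil Dlab and Claus Michael Ringel.
\newblock The module theoretical approach to quasi-hereditary algebras.
\newblock In {\em Representations of algebras and related topics}, volume 168 of {\em London Mathematical Society Lecture Note Series}, pages 200--224. Cambridge University Press, 1992.

\bibitem[Dro80]{Dro80}
Yurii A. Drozd.
\newblock Tame and wild matrix problems.
\newblock In {\em Representation theory II}, volume 832 of {\em Lecture Notes in Mathematics}, pages 242--258. Springer, 1980.

\bibitem[Eck18]{Eck18}
Sebastian Eckert.
\newblock Tame hereditary path algebras and amenability.
\newblock arXiv:1808.02092, 2018.

\bibitem[Eck20a]{Eck20a}
Sebastian Eckert.
\newblock Wild Kronecker quivers and amenability.
\newblock arXiv:2011.02040, 2020.

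\bibitem[Eck20b]{Eck20b}
Sebastian Eckert.
\newblock Tame (hereditary) algebras of amenable representation type.
\newblock arXiv:2012.08461, 2020.

\bibitem[Eck22a]{Eck22a}
Sebastian Eckert.
\newblock Clannish algebras are of amenable representation type.
\newblock arXiv:2208.08838, 2022.

\bibitem[Eck22b]{Eck22b}
Sebastian Eckert.
\newblock {\em Hyperfinite families, amenable representation type and non-amenability of controlled wild algebras}.
\newblock PhD thesis, Universit\"at Bielefeld, 2022.

\bibitem[Ele17]{Ele17}
G\'abor Elek.
\newblock Infinite dimensional representations of finite dimensional algebras and amenability.
\newblock {\em Mathematische Annalen}, 369:397--439, 2017.

\bibitem[KKO14]{KKO14}
Steffen Koenig, Julian K\"ulshammer, and Sergiy Ovsienko.
\newblock Quasi-hereditary algebras, exact Borel subalgebras, $A_\infty$-categories and boxes.
\newblock {\em Advances in Mathematics}, 262:546--592, 2014.

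\bibitem[KM21]{KM21}
Julian K\"ulshammer and Vanessa Miemietz.
\newblock Uniqueness of exact Borel subalgebras and bocses.
\newblock arXiv:2109.03586, 2021.

\bibitem[LT80]{LT80}
Richard J. Lipton and Robert E. Tarjan.
\newblock Applications of a planar separator theorem.
\newblock {\em SIAM Journal on Computing}, 9(3):615--627, 1980.

\bibitem[OPV06]{OPV06}
Uri Onn, Amritanshu Prasad, and Leonid Vaserstein.
\newblock A note on Bruhat decomposition of $\mathrm{GL}(n)$ over local principal ideal rings.
\newblock {\em Communications in Algebra}, 34(11):4119--4130, 2006.

\bibitem[Pe\~n91]{Pen91}
Jos\'e Antonio de la Pe\~na.
\newblock On the dimension of the module-varieties of tame and wild algebras.
\newblock {\em Communications in Algebra}, 19(6):1795--1807, 1991.

\bibitem[Rei24]{Rei24}
Markus Reineke.
\newblock Expander representations of quivers.
\newblock arXiv:2411.15609, 2024.

\bibitem[Ro\u\i79]{Roi79}
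Andrei V. Ro\u\i ter.
\newblock Matrix problems and representations of BOCSes.
\newblock In {\em Representations and quadratic forms}, pages 3--38. Akad. Nauk Ukrain. SSR, Inst. Mat., Kiev, 1979.

\bibitem[Ser00]{Ser00}
Vladimir V. Sergeichuk.
\newblock Canonical matrices for linear matrix problems.
\newblock {\em Linear Algebra and its Applications}, 317:53--102, 2000.

\bibitem[ZX14]{ZX14}
Yingbo Zhang and Yunge Xu.
\newblock Homogeneity implies tameness.
\newblock arXiv:1403.5930, 2014.

\end{thebibliography}

\end{document}
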